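\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Fourier Decay at Critical Coupling]{Power Fourier Decay for the Critical Almost Mathieu Operator and the Hofstadter Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

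\begin{abstract}
We prove that the density of states of the critical almost Mathieu operator has power Fourier decay for every frequency of bounded type, including the golden mean. For the Hofstadter Hamiltonian, every transition amplitude decays like a power of time, without time averaging, although the spectrum is a Cantor set of zero measure. In particular, this spectrum has positive Fourier dimension.

The proof embeds the almost Mathieu cocycle in a two-parameter family on which the Lyapunov exponent generates a periodic Hamiltonian flow. This yields two-sided bounds, at every scale, for the nonlinearity of the maps that shift gap labels. A general cancellation theorem converts these bounds into Fourier decay.
\end{abstract}

\maketitle

\section{Introduction}

The Fourier transform of a spectral measure is the amplitude for a quantum state to be found where it started. For a singular continuous measure, Wiener's theorem makes this amplitude small on average in time, and dimension estimates give rates for the average \cite{Last}. Neither excludes revivals at arbitrarily late times. For example, no probability measure on the middle-third Cantor set has a Fourier transform that tends to zero. This paper rules out such revivals for a basic physical model with Cantor spectrum, a lattice electron in a magnetic field.

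\subsection{The critical almost Mathieu operator and main results}

For $\alpha$ irrational and $\theta\in\T=\R/\Z$, let
$$
(H_{\lambda,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+2\lambda\cos\bigl(2\pi(\theta+n\alpha)\bigr)u_n .
$$
Denote its spectrum by $\Sigma$ and its integrated density of states by $N$. Then
$$
\widehat N(t):=\int e^{-itE}\,dN(E)=\int_\T\langle\delta_0,e^{-itH_{\lambda,\alpha,\theta}}\delta_0\rangle\,d\theta .
$$
For Diophantine $\alpha$ and $0<\lambda<1$, Wang and Zhou \cite{WZ} proved that the integrand is $O(|t|^{-1/2})$, uniformly in $\theta$. By Aubry duality, $\widehat N(t)=O(|t|^{-1/2})$ for $\lambda>1$ as well. In both cases $dN$ is absolutely continuous.

At the critical coupling $\lambda=1$, the spectrum has zero measure \cite{AK} and Hausdorff dimension at most $1/2$ \cite{JK}. In this case $dN$ is also the spectral measure of each lattice site for the Hofstadter Hamiltonian \cite{Hof} on $\ell^2(\Z^2)$,
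$$
(\mathcal H_\alpha\psi)(j,l)=\psi(j+1,l)+\psi(j-1,l)+e^{2\pi ij\alpha}\psi(j,l+1)+e^{-2\pi ij\alpha}\psi(j,l-1).
$$
Slow decay of time-averaged correlations at critical coupling was observed numerically in \cite{KPG,ZM}. To our knowledge, it was not known for any irrational $\alpha$ whether $\widehat N(t)\to0$.

\begin{problem}
At critical coupling, does the return amplitude decay without time averaging? Does it obey a power bound?
\end{problem}

We answer both questions affirmatively when $\alpha$ is of \emph{bounded type}, that is, when $\inf_{k\ne0}|k|\,\|k\alpha\|_{\R/\Z}>0$. This class contains all quadratic irrationals.

\begin{theorem}\label{thm:main}
Let $\lambda=1$ and let $\alpha$ be of bounded type. There exist $\delta,C>0$ such that, for every Lipschitz function $g$ on $\Sigma$ and every $t\in\R$,
$$
\Big|\int g(E)e^{-itE}\,dN(E)\Big|\le C\bigl(\|g\|_\infty+\operatorname{Lip}g\bigr)(1+|t|)^{-\delta}.
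$$
\end{theorem}

\begin{theorem}\label{thm:hof}
With $\alpha$ and $\delta$ as above, all finitely supported $\varphi,\psi\in\ell^2(\Z^2)$ satisfy
$$
|\langle\varphi,e^{-it\mathcal H_\alpha}\psi\rangle|\le C_{\varphi,\psi}(1+|t|)^{-\delta}.
$$
In particular, $e^{-it\mathcal H_\alpha}\to0$ weakly as $|t|\to\infty$.
\end{theorem}

Fourier inversion gives a geometric consequence.

\begin{corollary}
For $\alpha$ of bounded type, the Hofstadter spectrum $\Sigma$ has positive Fourier dimension. If $d>1/\delta$, the $d$-fold convolution of $dN$ has a continuous density, and the $d$-fold sum $\Sigma+\dots+\Sigma$ contains an interval.
\end{corollary}

The closest earlier result is Leclerc's power decay for the density of states of the weakly coupled Fibonacci Hamiltonian \cite{Lec}. It combines the sum-product method of Bourgain and Dyatlov \cite{BD} with the hyperbolicity of the trace map, and checks nonlinearity by an expansion in the coupling. In our setting there is no trace map and no small parameter.

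\begin{remark}
The dimension bound of \cite{JK} forces $\delta\le1/4$, so the decay exponent drops at the transition. Some arithmetic hypothesis is necessary. Indeed, power decay implies that $N$ is H\"older continuous, which fails for exponentially Liouville frequencies \cite{ALSZ}. We do not determine the optimal hypothesis or the optimal $\delta$. We also do not prove decay for the one-dimensional operator at a fixed phase.
\end{remark}

\subsection{Shifts of gap labels and cancellation}

From now on $\lambda=1$ and $\alpha$ is of bounded type. For $\xi\in\T\setminus\alpha\Z$, let $E(\xi)$ be the unique energy with $N(E(\xi))=\xi$ modulo one. The countable set $\alpha\Z$ is ignored in all suprema over $\xi$. Each function
$$
\Phi_m(\xi)=E(\xi+m\alpha)
$$
pushes Lebesgue measure forward to $dN$. We obtain cancellation by averaging over $m$.

Let $\cP(K)$ be the partition of $\T$ into open arcs by the points $k\alpha$, $|k|<K$. We call powers of two \emph{dyadic}, and write $\osc_JF$ for the diameter of $F(J)$.

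\begin{theorem}\label{thm:mixed}
There exist $C_0\ge1$, $a>0$ and a dyadic $\Lambda$ with the following property. Let $0\le m<m'<M$, let $K\ge M^{C_0}$ be dyadic, and put $F=\Phi_{m'}-\Phi_m$. If $J\in\cP(K)$, $J'\in\cP(\Lambda K)$ and $J'\subset J$, then
$$
a\osc_JF\le\osc_{J'}F\le\tfrac1{100}\osc_JF,\qquad \osc_JF\ge K^{-C_0}.
$$
\end{theorem}

Thus a shift of gap labels differs from a translation of the energy at every scale, with constants independent of the shift. The next theorem shows that this property alone produces a power saving.

\begin{theorem}\label{thm:cancel}
Let $p,a\in(0,1)$ and $A\ge1$. Let $\mathcal Q_0=\{X\},\mathcal Q_1,\dots$ be nested finite partitions of a probability space $(X,\mu)$, with $\mu(J')\ge p\mu(J)$ whenever $J'$ is a child of $J$. Let $\phi_1,\dots,\phi_M$ be real measurable functions, and put $d_J(m,m')=\osc_J(\phi_m-\phi_{m'})$. Suppose that, for all pairs $m\ne m'$ and every child $J'$ of every atom $J$,
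$$
a\,d_J\le d_{J'}\le\tfrac1{100}d_J,\qquad 1\le d_X\le M^A .
$$
Then there are $\epsilon,C>0$, depending only on $p,a,A$, such that
$$
\int_X\Big|\sum_{m=1}^Mb_me^{i\phi_m}\Big|\,d\mu\le CM^{1-\epsilon}\max_m|b_m|.
$$
\end{theorem}

\subsection{Difficulties and ideas of the proofs}

The middle-third example shows that bounded geometry cannot suffice. The main difficulty is the lower bound in Theorem~\ref{thm:mixed}.

Let $\gamma_k$ be the length of the gap with label $k$, and let $h_k$ be the maximum of the Lyapunov exponent $L$ on it. The shift of labels preserves $dN$. If it were nearly a translation on a piece of $\Sigma$, the Thouless formula would force it to nearly preserve the heights $h_k$ there. We show instead that $|h_{k+1}-h_k|\gtrsim\gamma_k$, and we prove a distortion bound of exactly the matching size.

Both facts come from a deformation that carries gap $k$ continuously to gap $k+1$. The deformed gaps fill a surface, on which $L$ generates a Hamiltonian flow. A Lax equation shows that all orbits have the same period, and this gives $h_k\asymp1/|k|$. The travel time between the two sides of a gap extends holomorphically and omits $\pm\pi$. Montel's theorem then shows that $h_k$ moves with speed comparable to $\gamma_k$. A partial-fraction expansion of the velocity of the spectrum gives the distortion bound.

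Several ideas are borrowed. Families of first-order trigonometric matrices appear in the work of Buslaev and Fedotov on Harper's equation \cite{BuF}. Ours has the form of a relativistic Toda Lax matrix; see \cite{HKT} for a related connection. We integrate the Lax equation by the classical factorization method \cite{RS}. Riedel \cite{Rie} proposed following gaps along a deformation by excluding critical points of $L$. On the way we recover, for bounded type, the openness of all gaps at critical coupling. That statement is due to Borgnia and Faust \cite{BoF} and to Avila, You and Zhou (see \cite{GJY}). The use of a summable residue expansion was suggested by \cite{WZ}. The two-term cancellation in Theorem~\ref{thm:cancel} is Dolgopyat's \cite{Dol}, in a form close to that of Dyatlov and Jin \cite{DJ}. We replace their regularity assumption on the set of phases by a matching argument.

Except in the proof of Theorem~\ref{thm:cancel}, constants depend only on $\alpha$ unless a subscript says otherwise. We repeatedly use that the atoms of $\cP(K)$ have length $\asymp1/K$.

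\section{A Hamiltonian deformation of the cocycle}

\subsection{The family and its comb maps}

For $s\in\R$ and $x\in\C$, put $r=\sqrt{1+s^2}$, $\vartheta=2\pi\theta$, and
\begin{equation}\label{eq:A}
A(s,x;\theta)=
\begin{pmatrix}\dfrac{r\sin sx}s&\dfrac{1-r\cos sx}{s^2}\\[2mm]1+r\cos sx&\dfrac{r\sin sx}s\end{pmatrix}
\begin{pmatrix}r-s\sin\vartheta&\cos\vartheta\\ s^2\cos\vartheta&r+s\sin\vartheta\end{pmatrix}.
\end{equation}
This is an $SL_2$ cocycle over the rotation by $\alpha$, analytic through $s=0$. At $s=0$ its orbits $(a_n,b_n)^T$ satisfy
\begin{equation}\label{eq:orbit}
2a_n=xb_n-b_{n-1},\qquad H_{1,\alpha,\theta+1/2}\,b=2x\,b .
\end{equation}
So $s=0$ is the almost Mathieu cocycle at energy $E=2x$.

Let $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $D_u=e^{iu\sigma_3}$. For $s\ne0$, put
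$$
\phi=\frac\pi2-sx,\qquad g_1=\frac{r+\sigma_1}s,\qquad g_2=r+s\sigma_1,
$$
$$
P=D_{\phi/2}\,g_1D_{\phi/2},\qquad Q=D_{\pi\theta}\,g_2D_{-\pi\theta},\qquad \hat A=PQ .
$$
The constant conjugation taking $\sigma_1$ to $\left(\begin{smallmatrix}0&1/s\\s&0\end{smallmatrix}\right)$ and $i\sigma_3$ to $\left(\begin{smallmatrix}0&-1/s\\s&0\end{smallmatrix}\right)$ takes $\hat A$ to $A$.

The Lyapunov exponent $L(s,x)$ is continuous \cite{BJ,JKS}. It is invariant under
\begin{equation}\label{eq:sym}
(s,\phi)\mapsto(-s,\phi+\pi),\qquad (s,\phi)\mapsto(-s,\phi),\qquad (s,\phi)\mapsto(1/s,\pi\alpha-\phi).
\end{equation}
The first map conjugates $\hat A$ by $\sigma_3$. The second, with $\theta\mapsto\theta+1/2$, changes its sign. For the third, we may take $s>0$. Then $\hat A$ is conjugate to $XY$, where $X=g_1D_{\phi/2+\pi\theta}$ and $Y=g_2D_{\phi/2-\pi\theta}$. Hence it is conjugate to $\sigma_1Y(\theta+\alpha)X(\theta)\sigma_1$. This is the product $XY$ at $(1/s,\pi\alpha-\phi,\theta+\alpha/2)$, because $g_1(s)=g_2(1/s)$.

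Put $\Sigma_s=\{x:L(s,x)=0\}$.

\begin{lemma}\label{lem:basic}
Let $s\in\R$ and $x\in\C$.
\begin{enumerate}
\item[(a)] The exponent of $A(s,x;\cdot+i\epsilon)$ is $\max\{L(s,x),2\pi|\epsilon|\}$. The cocycle $A(s,x;\cdot)$ is uniformly hyperbolic if and only if $x\notin\Sigma_s$.
\item[(b)] If $x\notin\Sigma_s$, no analytic invariant line field on $\T$ extends holomorphically to $\Im\theta>0$, or to $\Im\theta<0$.
\item[(c)] $\Sigma_s$ is a subset of $\R$ of zero Lebesgue measure.
\end{enumerate}
\end{lemma}

\begin{proof}
By Avila \cite{Av}, the exponent of an analytic $SL_2(\C)$ cocycle with irrational frequency is convex and piecewise affine in $\epsilon$, with slopes in $2\pi\Z$. If it is positive and affine near $\epsilon=0$, the cocycle is uniformly hyperbolic. The coefficients of $e^{\pm i\vartheta}$ in $A$ have rank one and trace one. Hence the exponent is $2\pi|\epsilon|+o(1)$ at infinity, and (a) follows.

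An extension as in (b) would triangularize the cocycle holomorphically on a half-cylinder. The exponent would there be the absolute value of an affine function of $\epsilon$, contrary to (a).

Nonreal $x$ are uniformly hyperbolic. For $s=0$ this follows from self-adjointness. For $s\ne0$, the matrices $g_1$ and $Q$ preserve the two discs bounded by the unit circle of $\mathbb P^1$, and $D_{\phi/2}$ strictly contracts one of them.

Finally, we use \cite[Theorems A and A$'$]{AK}. They apply to frequencies of bounded type, to analytic Schr\"odinger families, and to families of constant rotations of an analytic $SL_2(\R)$ cocycle homotopic to the identity. They state that almost every member is nonuniformly hyperbolic or analytically reducible. For $s\ne0$, the shift $\theta\mapsto\theta-\phi/2\pi$ turns $XY$ into $g_1QD_\phi$, so our family is of the second kind. By (a), both alternatives force $L>0$.
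\end{proof}

For $x\notin\Sigma_s$, let $S(\theta)$ be the matrix equal to $1$ on the unstable line and to $-1$ on the stable line. Locally $L=\Re\chi$, where $\chi$ is holomorphic in the parameters and
\begin{equation}\label{eq:dchi}
d\chi=\frac12\int_\T\tr(SA^{-1}dA)\,d\theta .
\end{equation}
At real parameters, $d\chi=dL$.

We recall the standard description of $L$ by the rotation number \cite{JM,AK2} and by a comb map \cite{EY}. For $\Im x>0$ and every real $s$, the cocycle \eqref{eq:A} maps the upper half-plane into itself. Hence the complex rotation number
$$
w_s=\pi N_s+iL(s,\cdot)=i\chi+\text{const}
$$
is holomorphic on $\C^+$, and jointly continuous in $(s,x)$ up to real $x$. We normalize it by $N_0(x)=N(2x)$ on $\R$. On the real line, $N_s$ is nondecreasing and $dN_s$ has support $\Sigma_s$. On gaps, $N_s$ takes values in $\Z+\alpha\Z$. Moreover,
\begin{equation}\label{eq:riesz}
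\Im\partial_x\chi=-\int\frac{\Im x\,dN_s(v)}{|x-v|^2},\qquad \partial_x^2\chi=-\int\frac{dN_s(v)}{(x-v)^2}.
\end{equation}
In particular, $\Re w_s'>0$ on $\C^+$, and $L$ is strictly concave on each gap.

For $s\neq0$, the dominant entry of $P$ gives $\Re w_s=|s|\Re x+\pi/2+o(1)$ modulo $\pi$ as $\Im x\to\infty$. Together with \eqref{eq:sym} and continuity in $s$, this yields, for real $x$,
\begin{equation}\label{eq:Nsym}
\begin{gathered}
N_s(x+\pi/|s|)=N_s(x)+1,\qquad N_{-s}(-x)=1-N_s(x),\\
N_{-1}(x+\pi\alpha)\equiv N_1(x)+\alpha\pmod 1 .
\end{gathered}
\end{equation}
Each of these three changes of variables preserves $L$.

For $k\ne0$, let $G_k(s)$ be the possibly empty gap on which $N_s$ equals the fractional part $\{k\alpha\}$. Let $G_0(s)$ be the gap on which $N_s=1$. Denote by $\gamma_k(s)$ the length of the gap, by $h_k(s)$ the supremum of $L$ on it (zero if it is empty), and by $c_k(s)$ the maximum point. On an open bounded gap, $h_k$ is analytic in $s$ and
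$$
h_k'(s)=(\partial_sL)(s,c_k(s)).
$$
The map $w_s$ is conformal onto the comb $\Omega_s$ obtained from $\C^+$ by removing vertical \emph{teeth} of height $h_k(s)$ over the points of $\pi(k\alpha+\Z)$. For $s=0$ we have $h_0=\infty$, and only the part $0<\Re w<\pi$ is kept.

\subsection{The Lax equation}

For a function $Y$ on $\T$, let $Y_>$ and $Y_<$ be its parts of positive and negative frequency, and let $[Y]$ be its mean.

\begin{lemma}\label{lem:lax}
On $\{L>0\}$ we have
\begin{equation}\label{eq:lax}
\partial_x\chi\,\partial_sA-\partial_s\chi\,\partial_xA=Z(\cdot+\alpha)A-AZ,\qquad Z=\tfrac i2(S_>-S_<)+Z_0,
\end{equation}
where $Z_0$ is traceless, independent of $\theta$, and continuous in $(s,x)$.
\end{lemma}

\begin{proof}
Let $s\ne0$. We may work with $\hat A$, since a constant conjugation depending on $s$ only changes $Z_0$.

For a traceless matrix $Y$, put $Y^\flat=\frac12(\sigma_3Y-Y\sigma_3)$ and $y_j=\frac12\tr(\sigma_jY)$. If $g=u+v\sigma_1$ with $u^2-v^2=1$, and $\tilde Y=gYg^{-1}$, then
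\begin{equation}\label{eq:flat}
\tilde Y^\flat g-gY^\flat=\frac vu\bigl(y_1(\sigma_3g+g\sigma_3)-(y_3+\tilde y_3)\sigma_1g\bigr).
\end{equation}
This is checked on the basis $\sigma_1,\sigma_3,\sigma_1\sigma_3$.

Define $\mathcal RY=Y_>-Y_<-[Y]^\flat$. This operator commutes with translations and with conjugation by $D_{\phi/2}$. Comparing Fourier coefficients gives
$$
D_{-\pi\theta}\,\mathcal R(D_{\pi\theta}YD_{-\pi\theta})\,D_{\pi\theta}=Y_>-Y_<+[Y]^\flat .
$$
Let $S'=QSQ^{-1}$, so that $PS'P^{-1}=S(\cdot+\alpha)$. Put
$$
p_0=\tfrac12\tr[\sigma_3(S+S')],\quad
p_1=\tfrac12\tr[\sigma_1D_{\phi/2}S'D_{-\phi/2}],\quad
p_2=\tfrac12\tr[\sigma_1D_{-\pi\theta}SD_{\pi\theta}].
$$
In the rest of this computation, $\partial_s$ is taken at fixed $\phi$. We have $s\partial_sg_1=-\sigma_1g_1/r$ and $s\partial_sg_2=s\sigma_1g_2/r$. So \eqref{eq:dchi} gives $\partial_\phi\chi=ip_0/2$ and $s\partial_s\chi=(sp_2-p_1)/r$. By \eqref{eq:flat},
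\begin{align*}
(\mathcal RS)(\cdot+\alpha)P-P\,\mathcal RS'&=-\frac{p_1}r(\sigma_3P+P\sigma_3)-p_0\,s\partial_sP,\\
(\mathcal RS')Q-Q\,\mathcal RS&=\frac{sp_2}r(\sigma_3Q+Q\sigma_3)-p_0\,s\partial_sQ .
\end{align*}
Multiply the first line by $Q$ on the right and the second by $P$ on the left, and add. Since $\partial_\phi\hat A=\frac i2(\sigma_3\hat A+P\sigma_3Q)$, the matrix $Z=\frac i2(\mathcal RS+sp_2\sigma_3/r)$ satisfies
$$
Z(\cdot+\alpha)\hat A-\hat AZ=s\partial_s\chi\,\partial_\phi\hat A-s\partial_\phi\chi\,\partial_s\hat A .
$$
In the coordinates $(s,x)$ this is \eqref{eq:lax}.

At $s=0$, no nonzero constant traceless matrix commutes with all $A(\theta)$. Thus \eqref{eq:lax} determines $Z_0$ continuously there, and the identity extends to $s=0$.
\end{proof}

We draw two consequences. Put $Z_\pm=Z\pm\frac i2S$. Then $Z_+$ has only nonnegative frequencies, and $Z_-$ only nonpositive ones.

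A continuous solution of $B(\cdot+\alpha)A=AB$ preserves the invariant splitting. By ergodicity it is a constant linear combination of $1$ and $S$. Lemma~\ref{lem:basic}(b) therefore gives:
\begin{equation}\label{eq:scalar}
\text{such a solution is scalar if }B_<=0\text{ or }B_>0 .
\end{equation}
If $dL=0$ at a real point, then \eqref{eq:scalar} applies to $Z_\pm$, which is impossible since $Z_+-Z_-=iS$. Hence \emph{$L$ has no critical point in $\{(s,x)\in\R^2:L>0\}$}.

Next consider an orbit of the Hamiltonian flow
\begin{equation}\label{eq:flow}
\dot s=\partial_xL,\qquad \dot x=-\partial_sL,
\end{equation}
with time $\tau$, and solve $\dot B_\pm=Z_\pm B_\pm$ with $B_\pm(0)=1$. By \eqref{eq:lax}, both $B_\pm(\tau)$ conjugate the initial cocycle to the cocycle at time $\tau$. They therefore transport $S$, and
\begin{equation}\label{eq:twist}
(B_+)_<=0,\qquad (B_-)_>=0,\qquad B_-^{-1}B_+=e^{i\tau S|_{\tau=0}} .
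\end{equation}

\subsection{The surface of gaps}

By \eqref{eq:Nsym}, $h_k(s)=h_{-k}(-s)$ and $h_k(1)=h_{k+1}(-1)$. So there is a function $\fh$ on $(0,\infty)$ such that
$$
h_k(s)=\fh(|2k+s|),\qquad |s|\le1,\quad (k,s)\neq(0,0).
$$

\begin{proposition}\label{prop:area}
The function $\fh$ is continuous and decreases strictly from $\infty$ to $0$. There is a constant $\varpi>0$ such that
\begin{equation}\label{eq:area}
\int_0^1\bigl|\{x\in[0,\pi/s):L(s,x)<y\}\bigr|\,ds=\varpi y,\qquad y>0 .
\end{equation}
\end{proposition}

\begin{proof}
Continuity of $\fh$, and $\fh(0+)=\infty$, follow from the continuity of $L$ and $N_s$ and the local constancy of labels. The convex hull of $\{x:0<N_s(x)<1\}$ is bounded uniformly for $|s|\le1$. On a compact subset of $\{L>0\}$ only finitely many labels occur. Hence $\fh(\kappa)\to0$ as $\kappa\to\infty$.

Since $L$ has no critical point, $h_k'\ne0$ on open gaps. By \eqref{eq:sym}, $h_k(s)=h_{k+1}(-1/s)$ near $s=1$. Thus $\fh$ is strictly monotone on each component of $\{\fh>0\}$, and cannot tend to zero at both ends of a component. So $\{\fh>0\}=(0,\kappa_*)$. Finally $\kappa_*=\infty$, because $\Sigma_0$ has infinitely many gaps.

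Glue the strips $\{(s,x):|s|\le1,\ x\in G_k(s)\}$, $k\ge0$, as follows. Join the side $s=1$ of strip $k$ to the side $s=-1$ of strip $k+1$ by the transition map $(s,\phi)\mapsto(-1/s,\pi\alpha-\phi+j\pi)$, with the appropriate $j\in\Z$. In strip $0$, identify the half $s>0$ with the half $s<0$ by
$$
\iota(s,x)=(-s,\pi/s-x),
$$
which is the first map in \eqref{eq:sym}. All these maps preserve $L$ and $ds\wedge dx=-s^{-1}ds\wedge d\phi$. We obtain a real-analytic surface carrying the flow \eqref{eq:flow}. Its cross-sections are the gaps, indexed by $\kappa=2k+s\ge0$.

By concavity, the level set $\{L=y\}$ has two branches over $0<\kappa<\fh^{-1}(y)$. They meet at $\kappa=\fh^{-1}(y)$, and through $\iota$ they also meet at $\kappa=0$. So the level set is a single closed orbit, whose period $\varpi(y)$ is real analytic in $y>0$.

If $y>\fh(1)$, the orbit lies in strip $0$, and $\iota$ acts on the cocycle by a constant conjugation. Then \eqref{eq:scalar} and \eqref{eq:twist} show that $e^{i\varpi(y)S}$ is scalar, so $\varpi(y)\in\pi\Z$. By analyticity, $\varpi$ is constant on $(0,\infty)$.

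The area of $\{L<y\}$ in the surface is therefore $\varpi y$. By \eqref{eq:Nsym} and Lemma~\ref{lem:basic}(c), this area is the left side of \eqref{eq:area}.
\end{proof}

\section{Spectral geometry}

\subsection{Heights of the gaps}

\begin{proposition}\label{prop:height}
For $k\ne0$ and $|s|\le1$ we have $h_k(s)\asymp1/|k|$.
\end{proposition}

\begin{proof}
We show that $\fh(\kappa)\asymp1/\kappa$ for $\kappa\ge1$. For $0<s<1$, let $u_s=\Im w_s^{-1}$, extended by zero on the teeth and on $\R$. This function is continuous, subharmonic and $\pi$-periodic. It is nondecreasing in the vertical direction, because $\Re w_s'>0$.

Put $U_s(y)=\int_0^\pi u_s(\eta+iy)\,d\eta$. By the Cauchy--Riemann equations, $U_s'(y)$ is the integrand in \eqref{eq:area}. Thus
\begin{equation}\label{eq:U}
\int_0^1U_s'(y)\,ds=\varpi y,\qquad\int_0^1U_s(y)\,ds=\varpi y^2/2 .
\end{equation}

\emph{Upper bound.} Let $2y=\fh(\kappa)$. For every $s$, the teeth of height at least $2y$ cut $\{0<\Im w<2y\}$ into rectangles of width at most $d=C/\kappa$. In each rectangle, $u_s$ vanishes on three sides. Expanding its harmonic majorant in a sine series gives
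$$
U_s(y)\le2\sum_{n\ge1}e^{-n\pi y/d}\,U_s(2y).
$$
By \eqref{eq:U}, $e^{\pi y/d}\le9$, so $y\le d$.

\emph{Lower bound.} Let $y=\fh(\kappa)$. The teeth higher than $y$ are separated by at least $d=c/\kappa$. We may assume $d\ge100y$. Fix one such tooth, and let $\mathfrak m$ be the mass of $\Delta u_s$ on it between the heights $y$ and $2y$. By Jensen's formula, $u_s\ge c\mathfrak m$ at some point within distance $y$ of the midpoint of that segment. By monotonicity, the same bound holds on a ray $\eta_*+i[3y,\infty)$ within distance $y$ of the tooth.

Consider the half-strip of width $d/3$ above height $y$ that has this ray on one side and lies away from the tooth. It contains no tooth. From the point at height $2y$ and horizontal distance $v\in[y,d/6]$ from $\eta_*$, the ray has harmonic measure at least $cy/v$. Integrate in $v$, and sum over the teeth in one period. The half-strips are disjoint, so
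$$
y\log(d/y)\,\bigl(U_s'(2y)-U_s'(y)\bigr)\le CU_s(2y).
$$
By \eqref{eq:U}, $\log(d/y)\le C$.
\end{proof}

\subsection{Cells}

An open interval $J\subset(0,1)$ is a \emph{cell of order $K\ge1$} if, modulo one, its endpoints have the form $k\alpha$ with $|k|\le2K$, and it contains no $k\alpha$ with $|k|\le K/2$. Then $|J|\asymp1/K$. Atoms of $\cP(K)$ are cells of order $K$, and so are their translates by $m\alpha$ for $|m|<K/2$. We write $k\in J$ when $\{k\alpha\}\in J$.

A cell of order $K$ lies in an atom of $\cP(K')$ if $K'\le K/2$. It is a union of such atoms, up to endpoints, if $K'>2K$. So every cell belongs to a \emph{chain} $(0,1)=J_0\supset J_1\supset\cdots$, where $J_j$ has order $\asymp2^j$. The chain can be continued down to any point of $J\setminus\alpha\Z$.

Let $I_s(J)$ be the closure of $\{x\in\R:N_s(x)\in J\}$, and put
$$
\ell_s(J)=|I_s(J)|,\qquad \varepsilon_s(J)=\ell_s(J)/|J| .
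$$
We omit $s$ when it is fixed.

\begin{lemma}\label{lem:cell}
The following hold uniformly for $|s|\le1$ and for cells $J$ of order $K$.
\begin{enumerate}
\item[(a)] There is a point $p_J\in\Omega_s$, independent of $s$ and of height $\asymp|J|$, such that $z_J=w_s^{-1}(p_J)$ satisfies $\Im z_J\asymp\dist(z_J,I(J))\asymp\ell(J)$.
\item[(b)] If $k\in J$ and $|k|\le bK$, then $\gamma_k\ge c_b\ell(J)$.
\item[(c)] The rest of $\Sigma_s$, and the maximum points of the two adjacent gaps, are at distance at least $4c_1\ell(J)$ from $I(J)$.
\item[(d)] If $s\neq0$, the measure of $\{L<c_0/K\}$ in one period is at most $C\sum_{J\in\cP(K)}\ell(J)$.
\item[(e)] We have $\ell((0,1))\asymp1$. There is $\beta>0$ such that every cell $J'\subset J$ of order $K'\ge K$ satisfies
$$
c(K/K')^C\le\varepsilon(J')/\varepsilon(J)\le C(K/K')^\beta .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:height}, the teeth over $\pi J$ have height at most $C_1/K$, and the two teeth at its ends have height at least $3c_0/K$. Let $p_J$ lie above the midpoint of $\pi J$, at height $2C_1/K$.

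Take one of these teeth, of height at least $2\eta/K$, and the segment of heights $[\eta/K,2\eta/K]$ on a side facing $\pi J$. The teeth higher than $\eta/2K$ are $c\eta/K$-separated. So the segment is joined to $p_J$ by a corridor in $\Omega_s$ of width $c_\eta/K$ and length $C/K$. Its harmonic measure from $p_J$ is therefore at least $c_\eta$.

Apply this to the end teeth with $\eta=c_0$. We obtain intervals $I^-$ and $I^+$ in the two adjacent gaps. Each lies between $I(J)$ and the maximum point of its gap, and is seen from $z_J$ under an angle at least $c$. Consequently $|I^\pm|\gtrsim\Im z_J$, and the interval $I^*$ between them lies within $C\Im z_J$ of $z_J$.

Applied to an interior tooth with $|k|\le bK$, the same estimate gives $\gamma_k\ge c_b\Im z_J$. Such a tooth exists for some $b$ depending only on $\alpha$. This proves (a)--(c). The intervals $I^*$, $J\in\cP(K)$, cover $\{L<c_0/K\}$ modulo the period, which proves (d).

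The first claim in (e) follows from (a) and continuity in $s$. By (b), nested cells of comparable order have comparable $\ell$. This gives the lower bound in (e).

For the upper bound, take a chain and choose in each $J_j$ a gap whose label has size $\asymp2^j$. No gap is chosen more than $C$ times. By concavity, the integral of $L$ over the $j$-th gap is $\gtrsim|J_j|\ell(J_j)$. The Poisson formula at $z=z_{J_n}$ gives
$$
\frac1{\varepsilon(J_n)}\asymp\frac{L(z)}{\Im z}\ge\frac1\pi\int\frac{L(v)\,dv}{|v-z|^2}\ge c\sum_{j<n}\frac1{\varepsilon(J_j)} .
$$
So the partial sums on the right grow geometrically, and $\varepsilon(J_n)\le C2^{-\beta(n-j)}\varepsilon(J_j)$.
\end{proof}

\subsection{The speed of the heights}

\begin{proposition}\label{prop:speed}
For $k\ne0$ and $0<|s|<1$ we have $|h_k'(s)|\asymp\gamma_k(s)$.
\end{proposition}

\begin{proof}
By symmetry we may take $k\ge1$. Parametrize $G_k(s)$ by the increasing function $x(\zeta)$, $-1<\zeta<1$, defined by
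$$
L(s,x(\zeta))=h_k(1-\zeta^2).
$$
For $0<\zeta<1$, let $\tau(\zeta)$ be the time the flow takes from $(s,x(-\zeta))$ to $(s,x(\zeta))$. This arc is the part of the level set with $\kappa>2k+s$. By transversality, $\tau$ is real analytic on $(0,1)$. At the turning point $\dot x=|h_k'|$, so
\begin{equation}\label{eq:tau0}
\lim_{\zeta\downarrow0}\frac{\tau(\zeta)}\zeta=\frac{2x'(0)}{|h_k'(s)|}.
\end{equation}

\emph{Step 1: $\tau$ is not uniformly small.} Let $K=3k$. For every $s'\in(0,1)$, each $J\in\cP(K)$ contains a label $j$ with $K\le|j|\le CK$ and $\gamma_j(s')\gtrsim\ell_{s'}(J)$. These gaps are cross-sections with $\kappa=|2j+s'|>2k+s$. Their heights exceed $2\eta h_k$, for a constant $\eta\in(0,\frac12)$. By concavity, $L>\eta h_k$ on at least half of each of them.

By Lemma~\ref{lem:cell}(d) and \eqref{eq:area}, the region $\{\kappa>2k+s,\ L>\eta h_k\}$ has area $\gtrsim1/K\asymp h_k$. This area is the integral of the travel time over the levels in $(\eta h_k,h_k)$. With $\zeta_1=\sqrt{1-\eta}$, we conclude that
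\begin{equation}\label{eq:taubig}
\sup_{0<\zeta\le\zeta_1}\tau(\zeta)\ge c .
\end{equation}

\emph{Step 2: continuation of $x$.} Let $\mathcal D$ be the $c$-neighborhood of $[-\zeta_1,\zeta_1]$ in $\C$. For small $c$, independent of $k$ and $s$, the map $\zeta\mapsto\pi\{k\alpha\}+ih_k(1-\zeta^2)$ sends $\mathcal D\cap\C^+$ injectively into $\Omega_s$. Indeed, the other teeth higher than $\eta h_k/2$ are at distance $\gtrsim h_k$. Compose with $w_s^{-1}$ and reflect. Then $x(\zeta)$ extends univalently to $\mathcal D$, and $\Im x(\zeta)$ has the sign of $\Im\zeta$. Koebe's theorem and concavity give
\begin{equation}\label{eq:koebe}
x'(0)\asymp x(\zeta_1)-x(-\zeta_1)\asymp\gamma_k(s).
\end{equation}

\emph{Step 3: continuation of $\tau$.} The cocycles $A_\zeta=A(s,x(\zeta);\cdot)$, $\zeta\in\mathcal D$, are uniformly hyperbolic. Choose frames along their invariant lines, holomorphic in $\zeta$ and analytic in $\theta$. The diagonal multipliers have winding number zero by Lemma~\ref{lem:basic}(a). Since $\alpha$ is Diophantine, we can solve the cohomological equations for their logarithms. We obtain frames $W_\zeta$, holomorphic in $\zeta$, such that $W_\zeta(\cdot+\alpha)^{-1}A_\zeta W_\zeta$ is diagonal and independent of $\theta$. Its entries are holomorphic with moduli $|e^{\pm h_k(1-\zeta^2)}|$, so they are even in $\zeta$.

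It follows that the continuous solutions of $B(\cdot+\alpha)A_{-\zeta}=A_\zeta B$ are the linear combinations of
$$
B_1=W_\zeta\begin{pmatrix}1&0\\0&0\end{pmatrix}W_{-\zeta}^{-1},\qquad
B_2=W_\zeta\begin{pmatrix}0&0\\0&1\end{pmatrix}W_{-\zeta}^{-1}.
$$
The range of $B_j$ is an invariant line field. By Lemma~\ref{lem:basic}(b), $(B_j)_<\ne0$ and $(B_j)_>\ne0$ for every $\zeta\in\mathcal D$.

For small $\zeta>0$ the orbit arc stays in one strip, so \eqref{eq:twist} applies. It shows that
\begin{equation}\label{eq:beta}
(B_1+\beta_+B_2)_<=0,\qquad(B_1+\beta_-B_2)_>=0,\qquad\beta_-/\beta_+=e^{2i\tau(\zeta)}
\end{equation}
for some numbers $\beta_\pm$. Linear dependence of two sequences of Fourier coefficients means the vanishing of their $2\times2$ minors, so it persists throughout $\mathcal D$. The first two identities in \eqref{eq:beta} thus define holomorphic, nowhere vanishing functions $\beta_\pm$ on $\mathcal D$. The third extends $\tau$ holomorphically to $\mathcal D$, with $\tau(0)=0$. By real analyticity, the extension is the travel time on all of $(0,\zeta_1]$.

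\emph{Step 4: omitted values.} Suppose $\tau(\zeta)\in\pi\Z$. Then $\beta_+=\beta_-$, so $B_1+\beta_+B_2$ is a constant conjugacy from $A_{-\zeta}$ to $A_\zeta$. In the form $\hat A$, the coefficients of $e^{\pm i\vartheta}$ have the two coordinate axes as kernels. Hence the conjugacy is diagonal, and it preserves $[\hat A_{11}]=r^2e^{i\phi}/s$. Thus $s(x(\zeta)-x(-\zeta))\in2\pi\Z$.

For nonreal $\zeta$ this number is nonreal. For real $\zeta$ its modulus is less than $\pi$, since a gap is shorter than the period. Therefore $\zeta=0$.

So the functions $\tau$, for all $k$ and $s$, omit $\pm\pi$ on $\mathcal D$ and vanish at $0$. By Montel's theorem they are locally uniformly bounded, and $\tau'(0)\le C$. The functions $\tau(\zeta)/\zeta$ have no zeros, by the above and \eqref{eq:tau0}. If $\tau'(0)\to0$ along a sequence, Hurwitz's theorem gives $\tau\to0$ locally uniformly, contrary to \eqref{eq:taubig}. Thus $\tau'(0)\asymp1$, and \eqref{eq:tau0} and \eqref{eq:koebe} finish the proof.
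\end{proof}

\section{Residue representation and distortion}

\subsection{The velocity of the spectrum}

As $s$ varies, the point $w_s^{-1}(p)$ moves with velocity
$$
V(s,x)=-\partial_s\chi/\partial_x\chi .
$$
This function is meromorphic in $x\notin\Sigma_s$. By \eqref{eq:riesz}, its poles are the maximum points of the gaps, with residues $\rho_k=-h_k'/\partial_x^2L(c_k)$.

For a cell $J$, let $\Gamma_J$ be the boundary of the $2c_1\ell(J)$-neighborhood of $I(J)$ in $\C$. By Harnack's inequality and Lemma~\ref{lem:cell}, $L\asymp|J|$ within distance $c_1\ell(J)$ of $\Gamma_J$. We claim that, for $|s|\le1$,
\begin{equation}\label{eq:chix}
|\partial_x\chi|\asymp|J|/\ell(J)\quad\text{on }\Gamma_J .
\end{equation}
Interior estimates give the upper bound, and also $|\partial_x^2\chi|\lesssim|J|/\ell(J)^2$. By \eqref{eq:riesz}, $|\partial_x\chi|\gtrsim|\Im x|\,|J|/\ell(J)^2$. It remains to treat the two real points of $\Gamma_J$. Beyond each of them, $\partial_xL$ keeps its sign on an interval of length $c_1\ell(J)$, where $|\partial_x^2L|\gtrsim|J|/\ell(J)^2$. This proves \eqref{eq:chix}.

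\begin{lemma}\label{lem:res}
For $0<|s|<1$ and $x\notin\Sigma_s$ inside $\Gamma_{(0,1)}$,
\begin{equation}\label{eq:res}
V(s,x)=V_0(s,x)+\sum_{k\ne0}\frac{\rho_k}{x-c_k},\qquad|\rho_k|\le C|k|\gamma_k^3 .
\end{equation}
Here $V_0$ is holomorphic in $x$, and is bounded on the $c$-neighborhood of $I((0,1))$ uniformly in $s$.
\end{lemma}

\begin{proof}
The atom $J$ of $\cP(|k|)$ containing $k\alpha$ has $\ell(J)\asymp\gamma_k$. So \eqref{eq:riesz} gives $|\partial_x^2L(c_k)|\gtrsim1/(|k|\gamma_k^2)$, and Proposition~\ref{prop:speed} bounds $\rho_k$.

Fix $s$, and let $x$ range over a bounded set. For complex $s'$ with $|s'-s|<c_s|\Im x|$, the cocycle $\hat A$ still maps a disc strictly into itself. Thus $L$ is positive and harmonic in $s'$ there, and $|\partial_s\chi|\le C_sL/|\Im x|$. The submean inequality for $|\partial_s\chi|^{1/2}$, on discs of radius $c_1\ell(J)$, gives
\begin{equation}\label{eq:chis}
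|\partial_s\chi|\le C_s|J|/\ell(J)\quad\text{on }\Gamma_J .
\end{equation}
Hence $|V|\le C_s$ on all the curves $\Gamma_J$.

The curves $\Gamma_J$, $J\in\cP(K)$, are disjoint, and by Lemma~\ref{lem:cell}(e) their total length is $O(K^{-\beta})$. Apply Cauchy's formula between them and $\Gamma_{(0,1)}$, and let $K\to\infty$. This gives \eqref{eq:res}, where $V_0$ is the Cauchy integral of $V$ over $\Gamma_{(0,1)}$. On that curve $V$ is bounded uniformly in $s$, by \eqref{eq:chix} and compactness.
\end{proof}

\subsection{Distortion of the shift of labels}

For $\xi\in(0,1)\setminus(\alpha\Z+\Z)$, let $x_s(\xi)$ be the point of $\Sigma_s$ where $N_s=\xi$.

\begin{proposition}\label{prop:dist}
We have $\gamma_k(s)\asymp\gamma_k(0)$ for $k\ne0$ and $|s|\le1$. At $s=0$, the heights $h_k$ decrease strictly with $|k|$, and
\begin{equation}\label{eq:hdiff}
|h_{k+1}-h_k|\ge c\gamma_k,\qquad k\ne0,-1 .
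\end{equation}
If $J$ and $J+\alpha$ are cells of the same order, then
\begin{equation}\label{eq:dist}
\osc_{(\xi,\xi')\in J\times J}\ \log\frac{E(\xi+\alpha)-E(\xi'+\alpha)}{E(\xi)-E(\xi')}\le C\varepsilon_0(J).
\end{equation}
\end{proposition}

\begin{proof}
Fix $0<|s|<1$, a point $\xi\in J$, and a chain $(J_j)$ shrinking to $\xi$ with $J_n=J$. By Lemma~\ref{lem:cell}(e), $|k|\gamma_k\lesssim\varepsilon(J_j)$ for $k\in J_j$. Together with Lemma~\ref{lem:cell}(c), this gives
\begin{equation}\label{eq:shell}
\sum_{k\in J_j}|\rho_k|\lesssim\varepsilon(J_j)\ell(J_j)^2,\qquad
\dist(c_k,I(J_{j+1}))\gtrsim\ell(J_j)\quad\text{for }k\notin J_{j+1}.
\end{equation}
Splitting the labels according to the sets $J_j\setminus J_{j+1}$, we obtain
\begin{equation}\label{eq:inner}
\sum_{k\in J}\frac{|\rho_k|}{|x_s(\xi)-c_k|^2}\lesssim\sum_{j\ge n}\varepsilon(J_j)\lesssim\varepsilon(J).
\end{equation}
Taking $J=(0,1)$, we see that \eqref{eq:res} defines $V$ at the points $x_s(\xi)$. We also see that its divided differences at these points,
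$$
V[x,x']=V_0[x,x']-\sum_{k\neq0}\frac{\rho_k}{(x-c_k)(x'-c_k)},
$$
are uniformly bounded.

Now let $x,x'$ range over $x_s(J)$. The terms with $k\in J$ contribute $O(\varepsilon(J))$, by \eqref{eq:inner}. By \eqref{eq:shell}, the oscillation of the remaining terms is at most
$$
C\ell(J)+C\sum_{j<n}\varepsilon(J_j)\frac{\ell(J)}{\ell(J_j)}
=C\ell(J)\Big(1+\sum_{j<n}\frac1{|J_j|}\Big)\lesssim\varepsilon(J).
$$
So $V[x,x']$ has oscillation $O(\varepsilon_s(J))$ on $x_s(J)^2$.

The points $z_{J_j}(s)$ solve $\partial_sz=V(s,z)$, and they converge nontangentially to $x_s(\xi)$. In particular $|z_{J_j}-c_k|\gtrsim|x_s(\xi)-c_k|$. By \eqref{eq:inner} and dominated convergence, $x_s(\xi)$ solves the same equation in integral form. Therefore
$$
\partial_s\log|x_s(\xi)-x_s(\xi')|=V[x_s(\xi),x_s(\xi')]\qquad\text{for a.e. }s .
$$
Thus the maps $x_0(\xi)\mapsto x_s(\xi)$ are uniformly bi-Lipschitz. This gives $\gamma_k(s)\asymp\gamma_k(0)$ and $\varepsilon_s(J)\asymp\varepsilon_0(J)$. Moreover, the logarithms of their divided differences oscillate by $O(\varepsilon_0(J))$ on $J\times J$.

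By \eqref{eq:Nsym}, $x_{-1}(\xi+\alpha)-x_1(\xi)$ is constant on $J$. In particular $\varepsilon_0(J+\alpha)\asymp\varepsilon_0(J)$. Composing the maps
$$
x_0(\xi)\mapsto x_1(\xi)\mapsto x_{-1}(\xi+\alpha)\mapsto x_0(\xi+\alpha)
$$
proves \eqref{eq:dist}. Finally, $\fh$ is monotone, so $|h_{k+1}(0)-h_k(0)|\ge\int_0^1|h_k'(s)|\,ds$. Proposition~\ref{prop:speed} gives \eqref{eq:hdiff}.
\end{proof}

\section{Fourier decay}

\subsection{Nonlinearity at every scale}

In this subsection $s=0$, and we use the energy variable $E=2x$ for $L$, $I(J)$ and $\ell(J)$. Fix $0\le m<m'<M$. For $J\in\cP(K)$ with $K>2M$ dyadic, the arcs $J^i=J+i\alpha$, $0\le i<M$, are cells of order $K$. Define
$$
R(\xi,\xi')=\frac{\Phi_{m'}(\xi)-\Phi_{m'}(\xi')}{\Phi_m(\xi)-\Phi_m(\xi')},\qquad
\varrho(J)=\sup_{J\times J}|R-1|,\qquad
e(J)=\sum_{i=m}^{m'-1}\varepsilon(J^i).
$$
By \eqref{eq:dist} and Lemma~\ref{lem:cell}(e),
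\begin{equation}\label{eq:R}
\osc_{J\times J}\log R\le Ce(J),\qquad e(J)\le CMK^{-\beta}.
\end{equation}
Choose a dyadic $K_1$ with $2M<K_1\le M^C$, such that $e(J)\le c_1/2$ whenever $K\ge K_1$. We may assume $c_1\le1/10$.

The next lemma shows that $R$ differs from $1$ by at least the order of the distortion bound.

\begin{lemma}\label{lem:key}
If $C_0$ is large and $K\ge M^{C_0}$, then $\varrho(J)\ge c\,e(J)$ for all $J\in\cP(K)$.
\end{lemma}

\begin{proof}
Write $I=I(J^m)$, $\ell=|I|$, $\varrho=\varrho(J)$ and $e=e(J)$. Suppose that $\varrho=\eta e$ with $\eta\le1$. We show that $\eta$ cannot be small.

Define $T(\Phi_m(\xi))=\Phi_{m'}(\xi)$ for $\xi\in J$, and extend $T$ to $I$ affinely across the gaps. Its divided differences lie in $[1-\varrho,1+\varrho]$. Put $b=\Phi_{m'}(\xi_0)-\Phi_m(\xi_0)$ for some $\xi_0\in J$, so that $|TE-E-b|\le\varrho\ell$ on $I$. Let
$$
f(E)=\int_{\T\setminus J}\log\frac{|E+b-\Phi_{m'}(\xi)|}{|E-\Phi_m(\xi)|}\,d\xi .
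$$
By Lemma~\ref{lem:cell}(c), $f$ extends holomorphically to the $c_1\ell$-neighborhood $\mathcal U$ of $I$.

The Thouless formula reads $L(E)=\int_\T\log|E-\Phi_i(\xi)|\,d\xi$, for every $i$. Using $i=m'$ at $TE$ and $i=m$ at $E$, we find
\begin{equation}\label{eq:thouless}
L(TE)-L(E)=f(E)+O(\varrho|J|),\qquad E\in I .
\end{equation}
Indeed, on $J$ the difference of the integrands is $O(\varrho)$. Outside $J$, replacing $TE$ by $E+b$ costs at most
$$
C\varrho\ell\sum_j\frac{|J_j|}{\ell(J_j^{m'})}\lesssim\varrho|J|,
$$
where $J_j$ runs over the dyadic ancestors of $J$.

We next prove that
\begin{equation}\label{eq:f2}
|f''|\le C|J|e/\ell^2\quad\text{on }\mathcal U .
\end{equation}
Let $J_j$ be an ancestor of order at least $K_1$, and put $\ell_j=\ell(J_j^m)$. By \eqref{eq:R} and $e\lesssim e(J_j)$, we have $\varrho(J_j)\lesssim e(J_j)$ and $\ell(J_j^{m'})\asymp\ell_j$. Applying \eqref{eq:R} to the pairs $(m,i)$ gives $\ell(J_j^i)/\ell_j\asymp\ell(J^i)/\ell$ for $m\le i<m'$. Summing over $i$,
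$$
|J_j|e(J_j)/\ell_j\asymp|J|e/\ell .
$$
Let $\xi\in J_j\setminus J_{j+1}$ and $z\in\mathcal U$. The numbers $z-\Phi_m(\xi)$ and $z+b-\Phi_{m'}(\xi)$ have modulus $\gtrsim\ell_j$, and they differ by $O(e(J_j)\ell_j)$. So these $\xi$ contribute to $f''(z)$ at most
$$
C|J_j|e(J_j)/\ell_j^2\lesssim|J|e/(\ell\ell_j).
$$
By Lemma~\ref{lem:cell}(e), the sum over $j$ is $O(|J|e/\ell^2)$. The points outside the ancestor of order $K_1$ contribute at most $CK_1^C$. Since $|J|e/\ell^2\ge1/\ell\ge cK$, this is also $O(|J|e/\ell^2)$ when $C_0$ is large. This proves \eqref{eq:f2}.

On $\Sigma\cap I$ the left side of \eqref{eq:thouless} vanishes, so $f=O(\eta|J|e)$ there. Rescale $I$ to $[0,1]$ and divide $f$ by $|J|e$. The resulting functions are bounded at $0$ and $1$. By \eqref{eq:f2}, they form a bounded holomorphic family on a fixed neighborhood of $[0,1]$. By Lemma~\ref{lem:cell}, the rescaled set $\Sigma\cap I$ contains, for every $n$, at least $n$ points that are $c_n$-separated. Any limit along a sequence with $\eta\to0$ therefore has infinitely many zeros in $[0,1]$, and vanishes identically. By \eqref{eq:thouless},
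\begin{equation}\label{eq:small}
\sup_I|L\circ T-L|\le o(1)\,|J|e\qquad\text{as }\eta\to0,
\end{equation}
uniformly in all the data.

Choose $k\in J^m$ with $|k|\le CK$. The map $T$ sends the gap with label $k$ onto the gap with label $k+m'-m$. So \eqref{eq:small} bounds $|h_{k+m'-m}-h_k|$. On the other hand, all the intermediate labels have the same sign. By monotonicity, \eqref{eq:hdiff} and Lemma~\ref{lem:cell}(b),
$$
|h_{k+m'-m}-h_k|\gtrsim\sum_{i=m}^{m'-1}\gamma_{k+i-m}\gtrsim\sum_{i=m}^{m'-1}\ell(J^i)=|J|e .
$$
Hence $\eta$ is bounded below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
We claim that, for $K\ge M^{C_0}$,
\begin{equation}\label{eq:oscF}
\osc_JF\asymp\varrho(J)\ell(J^m).
\end{equation}
The upper bound is immediate. For the lower bound, choose $\xi,\xi'\in J$ with $|R(\xi,\xi')-1|\ge\varrho(J)/2$. Let $\tilde J\in\cP(bK)$ contain $\xi$, where $b$ is a large dyadic constant.

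If $\xi'\notin\tilde J$, then $|\Phi_m(\xi)-\Phi_m(\xi')|\gtrsim\ell(J^m)$ by Lemma~\ref{lem:cell}, and we are done. If $\xi'\in\tilde J$, then \eqref{eq:R} and Lemma~\ref{lem:key} give
$$
\osc_{\tilde J\times\tilde J}\log R\le Cb^{-\beta}e(J)\le Cb^{-\beta}\min\{1,\varrho(J)\}.
$$
For large $b$, it follows that $|R-1|\ge\varrho(J)/4$ on all of $\tilde J\times\tilde J$. Evaluating near the endpoints of $\tilde J$ proves \eqref{eq:oscF}.

Let $J'\subset J$ belong to $\cP(\Lambda K)$. By \eqref{eq:oscF} and Lemma~\ref{lem:cell}(e), $\osc_{J'}F\le C\Lambda^{-1}\osc_JF$. Fix $\Lambda\ge100C$. Then $e(J)\lesssim e(J')\lesssim\varrho(J')$, so \eqref{eq:R} gives
$$
\varrho(J)\le\varrho(J')+Ce(J)\bigl(1+\varrho(J')\bigr)\lesssim\varrho(J').
$$
Thus $\osc_{J'}F\ge a\osc_JF$. Finally, $\osc_JF\gtrsim e(J)\ell(J^m)\gtrsim K^{-C}$. Enlarging $C_0$ completes the proof.
\end{proof}

\subsection{Cancellation}

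In this subsection, constants depend only on $p,a,A$. For a function $F$ on an atom $J\in\mathcal Q_j$, put
$$
\|F\|_J=\max\Big\{\sup_J|F|,\ \frac{16}a\sup_{i\ge0}\ \max_{\tilde J\in\mathcal Q_{j+i},\ \tilde J\subset J}100^i\osc_{\tilde J}F\Big\}.
$$

\begin{lemma}\label{lem:two}
Suppose that $a\le d_J(1,2)<1$ and $\|F_1\|_J,\|F_2\|_J\le1$. Then there are functions $F_1',F_2'$ with
$$
e^{i\phi_1}F_1+e^{i\phi_2}F_2=e^{i\phi_1}F_1'+e^{i\phi_2}F_2',
$$
whose norms are at most $1$ on every child of $J$, and both at most $1-c$ on some child.
\end{lemma}

\begin{proof}
Put $\psi=\phi_2-\phi_1$, $d=d_J(1,2)$ and $u=a/16$. Define
$$
F_1'=(1-u)F_1+ue^{i\psi}F_2,\qquad F_2'=(1-u)F_2+ue^{-i\psi}F_1 .
$$
The sum is preserved. On every child, the oscillation part of each norm is at most $1/50$. With $G=F_1-e^{i\psi}F_2$,
$$
|F_1'|^2=(1-u)|F_1|^2+u|F_2|^2-u(1-u)|G|^2,
$$
and the symmetric identity holds for $F_2'$.

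If $|F_2|\le1/2$ somewhere on $J$, then $|F_2|\le3/4$ on $J$, and we are done. Otherwise, choose two points of $J$ at which the values of $e^{i\psi}$ differ by at least $d/2$. The values of $G$ at these points differ by at least $d/4-a/8\ge d/8$. So $|G|\ge d/16$ at one of them. On the child containing that point, $\osc G\le d/50$, and hence $|G|\ge a/25$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cancel}]
We may assume $M\ge2$ and $\max|b_m|=1$. Choose $n\asymp\log M$ such that $d_J<a$ for all pairs and all $J\in\mathcal Q_n$.

\emph{Construction.} On each atom $J$ we construct a representation
$$
\sum_mb_me^{i\phi_m}=\sum_m\omega_m(J)F_me^{i\phi_m},\qquad0\le\omega_m(J)\le1,\quad\|F_m\|_J\le1 .
$$
On $X$, take $\omega_m=1$ and $F_m=b_m$.

Given the representation on $J$, call $\{m,m'\}$ an \emph{edge} if $a\le d_J(m,m')<1$. Assign nonnegative weights to the edges, with maximal total weight, subject to the condition that the weights at each index $m$ sum to at most $\omega_m(J)$. Call $m$ \emph{saturated at $J$} if equality holds. By maximality, every edge has a saturated end.

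Split each term according to these weights, apply Lemma~\ref{lem:two} to each edge, and recombine on each child by the triangle inequality. This gives representations with $\omega_m(J')\le\omega_m(J)$. If $m$ is saturated, the average of $\omega_m(J')$ over the children is at most $(1-pc)\omega_m(J)$.

For $\xi\in X$, let $J_j(\xi)\in\mathcal Q_j$ contain $\xi$. Let $\mathcal S_m(\xi)$ be the set of $j<n$ such that $m$ is saturated at $J_j(\xi)$. Successive conditioning gives
\begin{equation}\label{eq:mart}
\int\omega_m(J_n(\xi))\,(1-pc)^{-\#\mathcal S_m(\xi)}\,d\mu(\xi)\le1 .
\end{equation}

\emph{Few indices are rarely saturated.} Choose one point in each child of an atom $J$. Since $d_{J'}\le d_J/100$, the oscillation of $\phi_m-\phi_{m'}$ over these at most $1/p$ points is at least $d_J(m,m')/2$. So $d_J$ is comparable to a seminorm on a space of bounded dimension. Hence every set of indices of $d_J$-diameter less than $1$ is a union of at most $B=B(p,a)$ sets of diameter less than $a$.

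Fix $\xi$ and $\mathcal S\subset\{0,\dots,n-1\}$, and let $Y=\{m:\mathcal S_m(\xi)=\mathcal S\}$. Let $n_j$ be the least number of subsets of $Y$ of $d_{J_j(\xi)}$-diameter less than $a$ that cover $Y$. Then $n_0=\#Y$ and $n_n\le1$.

A set of diameter less than $a$ at level $j+1$ has diameter less than $1$ at level $j$. So $n_j\le Bn_{j+1}$. If $j\notin\mathcal S$, then $Y$ contains no edge at level $j$, and $n_j\le n_{j+1}$. Thus $\#Y\le B^{\#\mathcal S}$.

For a small constant $\eta>0$, the number of indices with $\#\mathcal S_m(\xi)\le\eta n$ is therefore at most
$$
\sum_{i\le\eta n}\binom niB^i\le M^{1/2}.
$$
For these indices use $\omega_m\le1$, and for the others use \eqref{eq:mart}. We obtain
$$
\int\Big|\sum_mb_me^{i\phi_m}\Big|\,d\mu\le M^{1/2}+M(1-pc)^{\eta n}\le CM^{1-\epsilon}.
$$
\end{proof}

\section{Proofs of the quasiperiodic applications}

\subsection{Proof of Theorem~\ref{thm:main}}

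\begin{proof}
Normalize $\|g\|_\infty+\operatorname{Lip}g=1$, and let $|t|$ be large. Put $M=\lfloor|t|^{1/(2C_0^2)}\rfloor$, and choose a dyadic $K\in[M^{C_0},2M^{C_0})$. Since Lebesgue measure is rotation invariant,
$$
\int g(E)e^{-itE}\,dN(E)=\sum_{X\in\cP(K)}\int_X\frac1M\sum_{m=0}^{M-1}g(\Phi_m)e^{-it\Phi_m}\,d\xi .
$$
On each $X$, replace $g(\Phi_m)$ by one of its values $b_m$. By Lemma~\ref{lem:cell}(e), the total error is $O(1/K)$.

Apply Theorem~\ref{thm:cancel} on $X$, with normalized Lebesgue measure, the partitions $\cP(\Lambda^jK)$, and $\phi_m=-t\Phi_m$. Its hypotheses hold by Theorem~\ref{thm:mixed}, because
$$
1\le|t|K^{-C_0}\le d_X\le16|t|\le M^{4C_0^2}.
$$
The integral is therefore $O(M^{-\epsilon}+K^{-1})=O(|t|^{-\delta})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hof}}

\begin{proof}
By Theorem~\ref{thm:main}, it suffices to show that the spectral measure of each pair of sites has a Lipschitz density with respect to $dN$.

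Let $q=e^{\pi i\alpha}$ and $(W_{m,n}\psi)(j,l)=q^{n(2j+m)}\psi(j+m,l+n)$. Then
$$
W_{m,n}W_{m',n'}=q^{mn'-nm'}W_{m+m',n+n'},\qquad\mathcal H_\alpha=\sum_{|m|+|n|=1}W_{m,n}.
$$
The functional $\langle\delta_0,\cdot\,\delta_0\rangle$ is a trace on the von Neumann algebra generated by these operators. So, up to constant phases, the measures in question are
$$
\nu_{m,n}=\langle\delta_0,W_{m,n}\mathbf1_{(\cdot)}(\mathcal H_\alpha)\delta_0\rangle .
$$
They satisfy $|\nu_{m,n}|\le\nu_{0,0}=dN$. Also $\nu_{m,n}=\nu_{-n,m}$, since this rotation preserves the multiplication rule, the trace and $\mathcal H_\alpha$.

\emph{Reduction to $\nu_{1,1}$.} We use the pair of difference equations familiar from \cite{Rie}. The trace property gives
$$
E\nu_{m,n}=q^{-n}\nu_{m+1,n}+q^n\nu_{m-1,n}+q^m\nu_{m,n+1}+q^{-m}\nu_{m,n-1},
$$
and the same identity with $q^{-1}$ in place of $q$. For $m,n\ge1$, the two identities determine $\nu_{m+1,n}$ and $\nu_{m,n+1}$ from the other three measures, since $q^{2(m+n)}\ne1$. The identity at $(m,0)$, $m\ge1$, then determines $\nu_{m+1,0}$, and the identity at the origin gives $\nu_{1,0}=E\,dN/4$. By induction on $|m|+|n|$, each $\nu_{m,n}$ is a combination of $dN$ and $\nu_{1,1}$ with coefficients polynomial in $E$.

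\emph{The density of $\nu_{1,1}$.} At $s=0$,
$$
A^{-1}\partial_sA=\sin\vartheta\begin{pmatrix}-1&-\cos\vartheta\\0&1\end{pmatrix}.
$$
Let $\mathsf G_\theta$ be the kernel of $(H_{1,\alpha,\theta}-2x)^{-1}$. By \eqref{eq:orbit}, $2a_0+b_0\cos\vartheta=(b_1-b_{-1})/2$. Writing $S$ in terms of the two Weyl solutions, we obtain
$$
\tfrac12\tr(SA^{-1}\partial_sA)=\sin\vartheta\,\bigl(\mathsf G_{\theta+1/2}(0,1)-\mathsf G_{\theta+1/2}(-1,0)\bigr).
$$
Integrate in $\theta$, and use the partial Fourier transform in $l$. This gives
\begin{equation}\label{eq:nu11}
\partial_s\chi(0,x)=2\sin\pi\alpha\int_\T\cos(\vartheta+\pi\alpha)\,\mathsf G_\theta(0,1)\,d\theta
=2\sin\pi\alpha\int\frac{d\nu_{1,1}(E)}{E-2x}.
\end{equation}
Since $|\nu_{1,1}|\le dN$, summing over a chain shows that \eqref{eq:chis} also holds at $s=0$. Moreover $|h_k'(0)|\lesssim\gamma_k(0)$, by Propositions~\ref{prop:speed} and~\ref{prop:dist} and continuity. Thus \eqref{eq:res} and \eqref{eq:inner} hold at $s=0$, with the same proofs.

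It follows that $V(0,\cdot)$ is Lipschitz on $\Sigma_0$. For $z\in\Gamma_J$ and $x\in\Sigma_0\cap I_0(J)$, we have $|z-c_k|\gtrsim|x-c_k|$ for all $k$, so $|V(0,z)-V(0,x)|\lesssim\ell_0(J)$. Integrate $\partial_s\chi=-V\partial_x\chi$ over $\Gamma_J$, and use \eqref{eq:chix} and \eqref{eq:nu11}. We find
$$
\sin\pi\alpha\cdot\nu_{1,1}\bigl(N^{-1}(J)\bigr)=V(0,x)|J|+O\bigl(\ell_0(J)|J|\bigr).
$$
Letting the cells shrink gives
$$
d\nu_{1,1}(E)=\frac{V(0,E/2)}{\sin\pi\alpha}\,dN(E).
$$
This density is Lipschitz, which proves the decay estimate. Weak convergence follows because finitely supported vectors are dense.
\end{proof}

\end{document}
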